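\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Injectivity radius, positive scalar curvature and surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a surgery theorem for metrics of positive scalar curvature and bounded geometry in which the bounds depend neither on the number of surgeries nor on the spheres along which they are done. It follows that every closed simply connected manifold of dimension $n\geq 5$ that admits positive scalar curvature has a metric with
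\[
\Scal\geq n(n-1),\qquad \inj\geq r_n,\qquad |K|\leq r_n^{-2},
\]
where $r_n>0$ depends only on $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

For a closed Riemannian manifold $(M,g)$ with sectional curvature $K$ and injectivity radius $\inj$ we consider the scale invariant quantity
\[
\beta(M,g):=\frac{\min\Scal}{\max\{\max|K|,\ \inj^{-2}\}}.
\]
It is positive exactly when $g$ has positive scalar curvature. We show that on simply connected manifolds it can then be made larger than a dimensional constant, however complicated the topology is.

\begin{theorem}\label{thm.main}
For every $n\geq5$ there is $\beta_n>0$ with the following property. If a closed simply connected $n$-manifold $M$ admits a metric of positive scalar curvature, then it admits a metric $g$ with
\[
\beta(M,g)\geq\beta_n .
\]
\end{theorem}

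After rescaling, $g$ satisfies $\Scal\geq n(n-1)$, $\inj\geq r_n$ and $|K|\leq r_n^{-2}$, where $r_n^2=\beta_n/(n(n-1))$.

Section~\ref{sec.back} explains the question of Gromov to which this result belongs. The underlying surgery theorem is stated in Section~\ref{sec.strong}, and its consequences, among them Theorem~\ref{thm.main}, are derived in Section~\ref{sec.appl}. In Section~\ref{sec.bounded} we carry positive scalar curvature from one level set of a function to another with uniform bounds. The material for a suitable function on an arbitrary trace of surgeries is prepared in Sections~\ref{sec.Q} and~\ref{sec.psi}. The surgery theorem is proved in Section~\ref{sec.proof}.

\subsection{Green's inequality and Gromov's question}\label{sec.back}

Let $(M,g)$ be a closed $n$-manifold with $\Scal\geq n(n-1)$. Green \cite{green} proved that $\inj\leq\pi$, with equality only for the round sphere. The topology of $M$ can force a smaller value. For example, on $S^2\times T^{n-2}$ with $3\leq n\leq7$ one has $\inj\leq2\pi/n$, see Gromov \cite{gromov.inj} and Richard \cite{richard}.

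In \cite[Section~1.1]{gromov.inj} Gromov points out how little is known about the dependence of such bounds on the topology. He asks when a metric $g_0$ of positive scalar curvature can be joined, through such metrics, to one with
\begin{equation}\label{eq.gromov}
\Scal\geq n(n-1),\qquad \inj\geq r,
\end{equation}
for a given $r>0$, and he singles out the simply connected case. The first thing to decide is whether there is any $r>0$ for which metrics satisfying \eqref{eq.gromov} exist on all simply connected $n$-manifolds of positive scalar curvature. To our knowledge this was open. Theorem~\ref{thm.main} settles it for $n\geq5$.

The manifolds in question are known. Positive scalar curvature survives surgeries of codimension at least $3$, by Gromov and Lawson \cite{gl} and Schoen and Yau \cite{sy}. By \cite{gl} and Stolz \cite{stolz}, a closed simply connected manifold of dimension at least $5$ admits positive scalar curvature if and only if it is not spin, or is spin with vanishing $\alpha$-invariant.

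These constructions give no uniform bound for the injectivity radius. A surgery creates a neck which is much thinner than a tubular neighborhood of the surgery sphere. The next sphere may have to run through this neck many times, and then the next neck is thinner again. Neither the number of surgeries nor these multiplicities are bounded in terms of the dimension.

\subsection{A stronger form of the main result}\label{sec.strong}

We call a compact bordism $W$ from a closed $n$-manifold $M$ to a closed $n$-manifold $N$ \emph{admissible} if the inclusion $N\to W$ is $2$-connected. The manifolds need not be connected. The trace of any finite sequence of surgeries of codimension at least $3$ is admissible. Conversely, for $n\geq5$ an admissible bordism can be built on $M$ from handles of index at most $n-2$, see \cite{wall}.

Let $g$ be a metric of positive scalar curvature on $M$. Applying the Gromov--Lawson construction to one handle after the other gives such a metric on $N$. For $n\geq6$ its path component in the space of metrics of positive scalar curvature depends only on $W$ and on the path component $[g]$ of $g$. This is due to Walsh \cite{walsh} and Frenck \cite[Section~1.2]{frenck}. We denote this component by $\cS_W[g]$.

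\begin{theorem}\label{thm.surgery}
For every $n\geq5$ and $b>0$ there is $b'>0$ with the following property. Let $(M,g)$ be a closed Riemannian $n$-manifold with $\beta(M,g)\geq b$, and let $W$ be an admissible bordism from $M$ to $N$. Then $N$ has a metric $h$ with
\[
\beta(N,h)\geq b'.
\]
If $n\geq6$, then $h$ can be chosen in $\cS_W[g]$.
\end{theorem}

Thus arbitrarily many surgeries cause only a bounded loss. The reason is that the cell complex dual to a triangulation of $W$ has finitely many local models in each dimension, whatever the triangulation is. When it is magnified, nothing else remains visible. We find a spine of $W$ of codimension~$3$ inside such a dual complex, which meets $M$ in a prescribed way, and we encode it in a smooth function. An exponentially warped collar connects the scale of $M$ with the magnified interior of $W$.

\subsection{Applications}\label{sec.appl}

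The first corollary contains Theorem~\ref{thm.main}. It applies for instance to all finite groups and all finitely generated abelian groups.

\begin{corollary}\label{cor.group}
Let $n\geq5$, and let $\Gamma$ be a group that has a classifying space with finite $n$-skeleton. Then there is $\beta_{n,\Gamma}>0$ such that every closed connected $n$-manifold $N$ with fundamental group $\Gamma$ which admits positive scalar curvature has a metric $h$ with $\beta(N,h)\geq\beta_{n,\Gamma}$.
\end{corollary}

\begin{proof}
The normal $1$-type $B\to BO$ of $N$ is determined by a class in $H^1(\Gamma;\Z_2)$ and, if the universal cover is spin, a class in $H^2(\Gamma;\Z_2)$. There are finitely many possibilities, so we may fix one. The space $B$ fibers over $B\Gamma$ with fiber $B\mathrm{Spin}$ or $B\mathrm{SO}$. By the Atiyah--Hirzebruch spectral sequence its $n$-th bordism group is finitely generated. Hence so is the subgroup of classes that contain a manifold of positive scalar curvature.

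Choose such manifolds $(P_1,g_1),\dots,(P_k,g_k)$ representing generators of this subgroup and their inverses. Then $N$ is $B$-bordant to a disjoint union $M$ of copies of the $P_j$, and on $M$ the invariant $\beta$ is at least as large as on $P_1\amalg\dots\amalg P_k$. Surgeries in the interior make the bordism admissible, see \cite[proof of Theorem~1]{kreck}. Now apply Theorem~\ref{thm.surgery}.
\end{proof}

For a large class of initial metrics we obtain the homotopy in Gromov's question as well. It suffices to apply Theorem~\ref{thm.surgery} to the round sphere.

\begin{corollary}\label{cor.homotopy}
For every $n\geq6$ there is $r>0$ such that the following holds. Let $(N,g_0)$ be obtained from the round $n$-sphere by finitely many Gromov--Lawson surgeries of codimension at least $3$ and homotopies of metrics of positive scalar curvature. Then $g_0$ can be joined, through metrics of positive scalar curvature, to a metric satisfying \eqref{eq.gromov} and $|K|\leq r^{-2}$.
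\end{corollary}

Here $r$ does not depend on the fundamental group of $N$. The corollary covers the infinitely many path components found by Carr \cite{carr} on $S^{4k-1}$, $k\geq2$.

\begin{corollary}\label{cor.open}
For every $n\geq5$ there is a complete connected $n$-manifold of bounded geometry with $\Scal\geq1$ which has every closed simply connected $n$-manifold of positive scalar curvature as a connected summand.
\end{corollary}

This is proved at the end of Section~\ref{sec.proof}. In dimension $3$ the situation is different. Bessi\`eres, Besson and Maillot \cite{bbm} showed that a complete orientable $3$-manifold of bounded geometry with $\Scal\geq1$ is a connected sum in which only finitely many types of prime summands occur.

\subsection{Related results and remaining questions}

The closest earlier result is the surgery formula of Ammann, Dahl and Humbert \cite{adh}. Combining it with the finite generation of bordism groups, as we do in Corollary~\ref{cor.group}, they bound the Yamabe invariant of the manifolds in Theorem~\ref{thm.main} from below by a positive dimensional constant. Their bound is a Sobolev inequality and does not control the curvature or the injectivity radius. Conversely, a positive lower bound for $\beta(M,g)$ gives one for the Yamabe constant of $g$, by the Sobolev inequality under bounds on curvature and injectivity radius \cite{hebey}. An exponential warping which levels off, like the one in Section~\ref{sec.def}, is used in \cite{adh} to define the neck metrics.

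That a uniformly controlled family of disjoint surgeries preserves bounded geometry and uniformly positive scalar curvature is known, see Whyte \cite{whyte} and, in dimension $3$, \cite{bbmm}. Proposition~\ref{prop.levels} is a version of this principle. Our task is to reduce an arbitrary sequence of surgeries to a bounded number of such families. Positive scalar curvature on the boundary of a neighborhood of a polyhedron of codimension $3$ goes back to Carr \cite{carr}, see also \cite[Section~1.3]{gromov.four}. A different quantitative form of surgery, aimed at total mean curvature, is developed in \cite{fhh}.

We do not answer every part of Gromov's question. The constants are obtained by compactness and are not explicit, and we say nothing about $r$ close to $\pi$. The homotopy is obtained, with a uniform $r$, only for metrics $g_0$ that arise by surgery from metrics with a given positive lower bound for $\beta$. Dimension $4$ is excluded by our use of the $s$-cobordism theorem.

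\section{Surgery in bounded geometry}\label{sec.bounded}

A complete Riemannian manifold $Z$, possibly with infinitely many components, has \emph{bounded geometry} if its injectivity radius is positive and $\sup|\nabla^j\Rm|<\infty$ for every $j\geq0$. A tensor field on $Z$ is called \emph{bounded} if it and each of its covariant derivatives are bounded. A diffeomorphism between two such manifolds is \emph{bounded} if it and its inverse have bounded derivatives of each positive order.

A metric $h$ on $Z$ is \emph{uniformly positive} if $h$ and $h^{-1}$ are bounded and $\inf\Scal^h>0$. Then $(Z,h)$ has bounded geometry, since a curvature bound and a lower bound for the volume of unit balls give a lower bound for the injectivity radius \cite{cgt}. If $dF$ is bounded and $|dF|$ is bounded away from zero on a level set of $F$, then this level set has bounded geometry in the induced metric.

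\begin{proposition}\label{prop.levels}
Let $Z$ be an $(n+1)$-manifold of bounded geometry, and let $F$ be a smooth function on $Z$ such that $dF$ is bounded. Let $t_0<t_1$ and $c>0$. Assume that at every point with $t_0\leq F\leq t_1$ and $|dF|\leq c$ we have
\begin{enumerate}
\item $t_0+c\leq F\leq t_1-c$,
\item $\nabla^2F\geq c$ on some $3$-dimensional subspace of the tangent space.
\end{enumerate}
If $F^{-1}(t_0)$ has a uniformly positive metric, then so does $F^{-1}(t_1)$. It is obtained from the given one by homotopies of metrics of positive scalar curvature and by the Gromov--Lawson surgeries belonging to a Morse function on $F^{-1}([t_0,t_1])$.
\end{proposition}

\begin{proof}
\emph{Step 1. We make $F$ uniformly Morse.}
Let $\nu(F)$ be the sum of $|dF|$ and the least absolute value of an eigenvalue of $\nabla^2F$. Cover $\{t_0+c\leq F\leq t_1-c\}$ by balls of a small fixed radius whose doubles lie in $\{t_0+c/2<F<t_1-c/2\}$. By bounded geometry the cover can be chosen to split into finitely many classes, such that the doubled balls in each class are disjoint.

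Consider the first class. In normal coordinates on the doubled balls, the pairs consisting of the metric and $F$ form a precompact family in $C^\infty$. Fix a cut-off function $\chi$ supported in the doubled ball and equal to $1$ near the closed smaller ball. For each pair in the closure of the family, Sard's theorem gives an arbitrarily small linear function $\ell$ with $\nu(F+\chi\ell)>0$ on the closed smaller ball. The same $\ell$ works, with a fixed lower bound, for all nearby pairs. So finitely many functions $\ell$ suffice. We obtain a bounded perturbation of $F$, as small in $C^2$ as we wish, for which $\nu$ is bounded away from zero on all balls of the class.

We treat the other classes in turn, with perturbations small enough to keep the lower bounds already obtained. Call the result $f$. It agrees with $F$ near the levels $t_0$ and $t_1$, and $\nu(f)$ is bounded away from zero between them. By (2) all critical points between these levels have index at most $n-2$.

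The Morse lemma now gives disjoint charts of a fixed size around these critical points, uniformly bounded together with their inverses, in which
\[
f=\mathrm{const}-|u|^2+|v|^2,\qquad (u,v)\in\R^k\times\R^{n+1-k},\quad k\leq n-2 .
\]
In each chart we add a small multiple of a fixed cut-off function, so that the critical value is moved into a fixed fine arithmetic progression. This creates no new critical points. After shrinking the charts we may therefore assume that $f$ has finitely many critical values in $[t_0,t_1]$. We use the gradient flow of $f$ for a bounded metric, with bounded inverse, that is Euclidean in the charts. It gives bounded diffeomorphisms between regular levels that have no critical value between them.

\emph{Step 2. We pass a critical value.}
Assume that this value is $0$, and let $\ep>0$ be small. In each chart around a critical point of level $0$ put
\[
A^\pm:=\{|v|^2-|u|^2=\pm\ep,\ |u||v|\leq\ep\}.
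\]
Then $A^-\cong S^{k-1}\times D^{n+1-k}$ and $A^+\cong D^k\times S^{n-k}$. The flow preserves $|u||v|$. It identifies the levels $-\ep$ and $\ep$ by a bounded diffeomorphism, once the parts of the sets $A^\pm$ with $|u||v|<\ep/4$ are removed. If $k=0$, then $A^-$ is empty and we give $A^+$ the round metric.

Let $k\geq1$, and let a uniformly positive metric on $f^{-1}(-\ep)$ be given. Its restrictions to the sets $A^-$ lie in a $C^\infty$-compact set $\mathcal G$ of metrics of positive scalar curvature on $S^{k-1}\times D^{n+1-k}$. We have $n+1-k\geq3$, and the construction of \cite{gl} changes a metric only in an arbitrarily small neighborhood of the surgery sphere. So for each $\gamma\in\mathcal G$ it gives a metric $\gamma'$ of positive scalar curvature on $A^+$ which agrees with $\gamma$ where $|u||v|\geq\ep/2$.

Let $\chi$ be a function of $|u||v|$ which vanishes up to $\ep/2$ and equals $1$ near $\ep$. For all $\gamma_1$ in a neighborhood of $\gamma$ in $\mathcal G$, the metrics
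\[
\gamma'+\chi(\gamma_1-\gamma)
\]
on $A^+$ have a common positive lower bound for the scalar curvature, and they agree with $\gamma_1$ near the boundary. Finitely many such neighborhoods cover $\mathcal G$. Inserting these metrics we obtain a uniformly positive metric on $f^{-1}(\ep)$.

The inserted metric is the result of a Gromov--Lawson surgery on $\gamma+\chi(\gamma_1-\gamma)$. If the neighborhoods are small, the segment from this metric to $\gamma_1$ has positive scalar curvature, and it is constant near the boundary. This proves the last assertion.
\end{proof}

\section{The subcomplex $Q$ and the function $G$}\label{sec.Q}

In this section $n\geq5$, and $W$ is a connected admissible bordism from $M$ to $N$. All triangulations are smooth, that is, each closed simplex is smoothly embedded.

\subsection{Construction of $Q$}

\begin{proposition}\label{prop.Q}
Every triangulation $T_0$ of $M$ extends to a triangulation $T$ of $W$ which has a subcomplex $Q$ with the following properties.
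\begin{enumerate}
\item $Q$ contains $N$ and the $2$-skeleton of $T$.
\item The simplices of $Q$ that are not in $N$ have dimension at most $3$.
\item $Q$ collapses simplicially to $N$.
\end{enumerate}
\end{proposition}

It matters that $T_0$ is not subdivided. The proof turns a handle decomposition into a discrete Morse function, compare \cite{benedetti}.

We say that a finite complex \emph{reduces} to a subcomplex if the latter is reached by elementary simplicial collapses and by deletions of maximal open simplices of dimension at least $3$. We use the following classical facts, see Whitehead \cite{whitehead} and Zeeman \cite[Chapters~I and~III]{zeeman}.
\begin{itemize}
\item Every compact subpolyhedron of a finite complex is a subcomplex of some stellar subdivision.
\item If a finite complex collapses to a subcomplex as a polyhedron, then it does so simplicially after some stellar subdivision.
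\item Simplicial collapses persist under stellar subdivision.
\end{itemize}
Reductions persist under stellar subdivision too, see Appendix~\ref{app.stellar}.

\begin{proof}[Proof of Proposition~\ref{prop.Q}]
Write $W=W'\cup(M\times[0,1])$, where $M\times\{0\}\subset\partial W'$. Extend $T_0$ to a triangulation of $W'$, see \cite[Theorem~10.6]{munkres}, and give $M\times[0,1]$ the usual triangulation by subdivided prisms. The resulting complex collapses simplicially to $W'$.

Since $(W',N)$ is $2$-connected and $\dim W'\geq6$, there is a piecewise linear handle decomposition $W_0\subset W_1\subset\dots\subset W_l=W'$ on a collar $W_0$ of $N$ with all indices at least $3$, see \cite{wall,rs}. Let $D_j$ be the core of the $j$-th handle. After a stellar subdivision all $W_j$ and $D_j$ are subcomplexes, and $D_j$ has a top-dimensional simplex $s_j$ in its interior. As polyhedra,
\[
W_j\searrow W_{j-1}\cup D_j,\qquad
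W_{j-1}\cup(D_j\setminus\operatorname{int}s_j)\searrow W_{j-1},\qquad
W_0\searrow N,
\]
the second by the annulus theorem. We make these collapses simplicial one after the other by further stellar subdivisions. All subdivisions are done at simplices of $W'$, so they do not affect $M\times\{1\}$. We obtain a triangulation $T$ of $W$ which extends $T_0$ and reduces to $N$.

Let $Q$ consist of $N$, the $2$-skeleton, and those $3$-simplices which are removed in the reduction together with a free $2$-dimensional face. The simplices of $Q$ not in $N$ are exactly those removed in collapses whose free face has dimension at most $2$. A face which is free in a complex is also free in every subcomplex containing both simplices of the pair. So these collapses, in the same order, collapse $Q$ to $N$.
\end{proof}

\subsection{Definition of $G$}

Let $\cV$ be the vertex set of $T$. We regard $|T|$ as a union of faces of the standard simplex in $\R^{\cV}$. The \emph{carrier} of $z\in|T|$ is the simplex with vertex set $\{v\mid z_v>0\}$, and $\hat\tau$ denotes the barycenter of a simplex $\tau$. From now on
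\[
\eta:=\frac1{20(n+2)} .
\]
On $|T|$ we have $\max_vz_v\geq|z|^2\geq20\eta$.

Fix a smooth non-decreasing function $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[10\eta,\infty)$. We set
\[
G(z):=\frac14|z|^2+\prod_{\sigma\in T\setminus Q}\Big(1-\prod_{v\in\sigma}\zeta(z_v)\Big).
\]
On a simplex $\tau$ only the factors with $\sigma\subset\tau$ differ from $1$. Hence $G|_\tau$ belongs to a finite list of smooth functions, and this list depends only on $n$.

Let $R$ be the vector field with components $R_v(z)=z_v(z_v-|z|^2)$. It is tangent to every simplex, so it defines a flow on $|T|$ which preserves each open simplex.

\begin{lemma}\label{lem.G}
\begin{enumerate}
\item $G>1$ on $Q$.
\item If $\tau\notin Q$, then $\dim\tau\geq3$ and $G=\frac14|z|^2$ near $\hat\tau$. In particular $0<G(\hat\tau)\leq\frac1{16}$.
\item In every simplex, $G$ increases strictly along the rays from the barycenter.
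\item $RG\geq0$, with equality only at barycenters.
\item Every forward orbit of $-R$ converges to the barycenter of its carrier.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Q$ the product equals $1$. Near the barycenter of $\tau\notin Q$ the factor belonging to $\tau$ vanishes. This gives (1) and (2).

The product is non-increasing in each $z_v$, and it depends on $z_v$ only where $z_v<10\eta$. Such a coordinate does not increase along a ray from the barycenter, nor along $R$. So the product does not decrease. Further, $|z|^2=|\hat\tau|^2+|z-\hat\tau|^2$ on $\tau$, and
\[
R|z|^2=2\sum_vz_v(z_v-|z|^2)^2 .
\]
This gives (3) and (4). Along $-R$ the least positive coordinate does not decrease. The orbit thus stays in a compact part of its open simplex, and (5) follows from (4).
\end{proof}

\section{Smooth barycentric coordinates}\label{sec.psi}

\subsection{Mollification}

Let $(M,g_M)$ be an $n$-manifold of bounded geometry with compact components. We call a triangulation of $M$ \emph{bounded} if the parametrizations $f$ of its $n$-simplices by the standard simplex satisfy uniform bounds for $df$, $df^{-1}$ and $\nabla df$. Such triangulations exist, see Appendix~\ref{app.triang}. Their barycentric coordinates $\lambda_v\colon M\to[0,1]$ are uniformly Lipschitz.

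For a point $p$ we put
\[
A(p):=\Big\{(a_v)\ \Big|\ \sum_va_v=0,\ \text{and } a_v=0\text{ if }\lambda_v(p)<\eta\Big\}.
\]
Note that $A(q)\subset A(p)$ for $q$ near $p$. We look for smooth functions $\psi_v$ which satisfy
\begin{equation}\label{eq.close}
|\psi_v-\lambda_v|\leq\eta\quad\text{for all }v,
\end{equation}
and, at every point $p$,
\begin{equation}\label{eq.gram}
C^{-1}|a|<\Big|\sum_va_v\,d\psi_v(p)\Big|<C|a|\quad\text{for all }a\in A(p)\setminus\{0\}.
\end{equation}
Fix a uniformly locally finite cover of $M$ by normal coordinate balls and a bounded partition of unity subordinate to it. Let $\psi_v^\ep$ be obtained by convolving $\lambda_v$ at scale $\ep$ in each chart and patching the results. For fixed $\ep$ these functions are bounded, uniformly in $v$.

\begin{lemma}\label{lem.moll}
There are $\ep_0>0$ and $C>1$ such that $\psi^\ep$ satisfies \eqref{eq.close} and \eqref{eq.gram} for all $\ep\leq\ep_0$.
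\end{lemma}

\begin{proof}
Only the lower bound in \eqref{eq.gram} is not immediate from the Lipschitz bound. Assume that it fails along sequences $\ep_i\to0$, $q_i\in M$ and unit vectors $a^i\in A(q_i)$, with constants tending to zero. Write $q_i=f_i(t_i)$, where $f_i$ parametrizes an $n$-simplex. We may assume $t_i\to t$. Let $\tau$ be the carrier of $t$, and let $p_i=f_i(t)$. For large $i$ the vector $a^i$ is supported on the vertices of $f_i(\tau)$, so we can view it as a tangent vector of $\tau$. Put $\xi_i=df_i(t)a^i$ and extend it as a constant vector field in normal coordinates at $p_i$.

The barycentric coordinates of the vertices of $f_i(\tau)$ are positive on a ball of fixed radius around $p_i$. Hence every $n$-simplex meeting this ball has $f_i(\tau)$ as a face. On each of these simplices $\lambda_v$ is smooth with bounded second derivatives, and its derivative at $p_i$ in the direction $\xi_i$ is $a^i_v$. So
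\[
d\lambda_v(\xi_i)=a_v^i+O(d(\cdot,p_i))
\]
almost everywhere near $p_i$. The derivatives of the partition of unity contribute $O(\ep_i)$ to $d\psi^{\ep_i}_v$. We get $d\psi_v^{\ep_i}(\xi_i)-a_v^i\to0$ at $q_i$, and hence $\sum_va_v^i\,d\psi_v^{\ep_i}(\xi_i)\to1$. As $|\xi_i|$ is bounded, this is a contradiction.
\end{proof}

Now let $W$ be a bordism whose incoming boundary consists of finitely many components of $M$. We denote their union by $M$ again. Let $T$ be any triangulation of $W$ that extends the given one, and set
\[
\widehat W:=W\cup(\partial W\times[0,\infty)).
\]
Let $x$ be the coordinate on $[0,\infty)$, extended by $0$ to $W$. We extend the barycentric coordinates to a map $\lambda\colon\widehat W\to|T|$ that is independent of $x$. The point of the next lemma is that the constant $C$ does not depend on $W$ or $T$.

\begin{lemma}\label{lem.ext}
There are a smooth map $\psi\colon\widehat W\to\R^{\cV}$ and a metric $g$ on $\widehat W$ which satisfy \eqref{eq.close} and \eqref{eq.gram} with the constant $C$ of Lemma~\ref{lem.moll}. For $x\geq3$ the map $\psi$ is independent of $x$ and $g$ is a product. On $M\times[3,\infty)$ we have $\psi=\psi^{\ep_0}$ and $g=g_M+dx^2$.
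\end{lemma}

\begin{proof}
Mollify $\lambda$ at a small scale $\ep\leq\ep_0$. Near the compact set $\{x\leq1\}$ we use finitely many charts of $\widehat W$. For $x>0$ we also mollify on the slices $\partial W\times\{x\}$, using on $M$ the charts fixed above. We patch with a cut-off function of $x$, so that only the second mollification is used for $x\geq1$.

The proof of Lemma~\ref{lem.moll} applies to the result. On the collar the simplices are replaced by prisms, and the vectors $\xi_i$ are tangent to the slices. So for small $\ep$ we have \eqref{eq.close}, and $a\mapsto\sum a_vd\psi_v(p)$ is injective on $A(p)$ for every $p$. On $M\times[1,2]$ we now let the scale increase smoothly with $x$ from $\ep$ to $\ep_0$, and we keep it equal to $\ep_0$ for larger $x$. Both properties are preserved, as they hold on each slice.

For a given $p$ we can choose a metric for which the injection above is an isometry at $p$. It satisfies \eqref{eq.gram} near $p$. Condition \eqref{eq.gram} is convex in the inverse metric, so local solutions can be patched with a partition of unity. We do this first on $N$, and take the corresponding product metric on $N\times(2,\infty)$. On $M\times(2,\infty)$ we take $g_M+dx^2$. Then we patch these with local solutions on $\{x<3\}$.
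\end{proof}

\subsection{The map $\omega$}

Fix a smooth function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta'>0$ on $(0,\infty)$ and $\theta(1)=1$. For $y\in\R^{\cV}$ there is exactly one $s=s(y)$ with $\sum_v\theta(y_v-s)=1$. It depends smoothly on $y$ and satisfies $s\geq\max_vy_v-1$. We define a smooth map $\omega$ from $\R^{\cV}$ to the standard simplex by
\[
\omega_v(y):=\theta(y_v-s(y)).
\]
It does not change if a constant is added to all $y_v$. Coordinates with $y_v\leq\max y-1$ have $\omega_v=0$, and omitting them does not change the other components.

A non-empty compact subset of a manifold or polyhedron is \emph{cell-like} if it is null-homotopic in each of its neighborhoods. This property does not depend on the embedding \cite{lacher}. A map is \emph{cell-like} if all its point inverses are.

\begin{lemma}\label{lem.cell}
Let $X$ be either $\{x\leq3\}\subset\widehat W$, with the complex $T$, or a slice $M\times\{x\}$ with $x\geq3$, with the complex $T_0$. Let $0<\rho\leq\eta$ be a constant and put $w:=\omega(\psi/\rho)$. Then $w(p)$ lies in the carrier of $\lambda(p)$, and $w$ is a cell-like map from $X$ onto the respective complex.
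\end{lemma}

\begin{proof}
If $\psi_v(p)\geq\max\psi(p)-\rho$, then $\lambda_v(p)\geq17\eta$. This proves the first assertion.

Let $z$ be a point of the complex, with carrier $\sigma$. Put $c_v=\theta^{-1}(z_v)\in(0,1]$ for $v\in\sigma$ and $c_v=0$ otherwise, and let $\phi_v=\psi_v-\rho c_v$. Then $w(p)=z$ if and only if $\max_u\phi_u(p)$ is attained at every vertex of $\sigma$. In other words $w^{-1}(z)=\{e=0\}$, where
\[
e:=\max_u\phi_u-\min_{v\in\sigma}\phi_v\geq0 .
\]
Define $e_0$ in the same way with $\lambda$ in place of $\phi$. Since $|\phi_v-\lambda_v|\leq2\eta$, we have
\[
\{e=0\}\subset\{e_0\leq4\eta\}\subset\{e\leq8\eta\}.
\]
The set in the middle is non-empty and contractible. Indeed, after retracting the collar it lies in the open star of $\sigma$. There it is star-shaped about $\hat\sigma$, because $e_0$ is convex on each simplex and vanishes at $\hat\sigma$.

Fix $v_0\in\sigma$. At a point with $e<9\eta$, we have $\lambda_u\geq\eta$ whenever $u\in\sigma$ or $u$ realizes the maximum of $\phi$. By \eqref{eq.gram} there is a vector field $Y$ near this point with
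\[
Y(\phi_u-\phi_{v_0})=-(\phi_u-\phi_{v_0})
\]
for all these $u$. It can be chosen tangent to $\partial X$, since $\partial_x\psi=0$ there. At nearby points no further vertex realizes the maximum. So a partition of unity gives a vector field on $\{e<9\eta\}$ which has the same property at each point.

Along its flow $\Phi_t$ the function $e$ is multiplied by $\exp(-t)$. In particular the flow exists on $\{e\leq8\eta\}$ for all $t\geq0$, and $\{e=0\}$ is non-empty and invariant. The restriction of $\Phi_t$ to $\{e=0\}$ is homotopic to the identity, and it is null-homotopic in $\{e\leq8\eta\exp(-t)\}$. Every neighborhood of $\{e=0\}$ contains one of these sets.
\end{proof}

\section{Proof of Theorem~\ref{thm.surgery}}\label{sec.proof}

\subsection{A version of Theorem~\ref{thm.surgery} for sequences}

\begin{theorem}\label{thm.seq}
Let $n\geq5$. Let $M_1,M_2,\dots$ be closed $n$-manifolds whose disjoint union carries a metric $g_M$ of bounded geometry with $\inf\Scal>0$. Let $W_i$ be an admissible bordism from $M_i$ to $N_i$. Then the disjoint union of the $N_i$ carries a metric of bounded geometry with $\inf\Scal>0$. If $n\geq6$, its restriction to $N_i$ can be chosen in $\cS_{W_i}[g_M|_{M_i}]$ for every $i$.
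\end{theorem}

This implies Theorem~\ref{thm.surgery}. Assume that the latter fails for some $n$ and $b$, and choose a counterexample $(M_i,g_i,W_i,N_i)$ for each $b'=1/i$. Scale $g_i$ so that $|K|\leq1$, $\inj\geq1$ and $\Scal\geq b$. Run the Ricci flow for a short time depending only on $n$. This preserves $\Scal\geq b$, changes the metrics by a bounded factor, and gives uniform bounds for the curvature and all its derivatives \cite{shi}. By \cite{cgt} the disjoint union now has bounded geometry, and Theorem~\ref{thm.seq} gives a contradiction.

For the proof of Theorem~\ref{thm.seq} we may assume that each $W_i$ is connected. Fix a bounded triangulation of $\coprod M_i$, and take $\ep_0$ and $C$ from Lemma~\ref{lem.moll}. On each $W_i$ choose $T$ and $Q$ by Proposition~\ref{prop.Q}, define $G$, and choose $\psi$ and $g$ by Lemma~\ref{lem.ext}. We usually omit the index $i$.

\subsection{Definition of the metric $\tilde g$ and the function $F$}\label{sec.def}

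Fix smooth non-decreasing functions $\alpha_1$ and $\alpha_2$ with
\begin{align*}
&\alpha_1(t)=1\ \text{ for }t\leq0, &&\alpha_1(t)=t\ \text{ for }t\geq2,\\
&\alpha_2(t)=t\ \text{ for }t\leq\eta/2, &&\alpha_2(t)=\eta\ \text{ for }t\geq1,
\end{align*}
and $\alpha_2(t)\leq t$. Let $0<\delta<\eta/4$. On $M\times[3,\infty)$ we set
\[
\rho:=\alpha_2\Big(\delta\,\alpha_1\Big(\frac{x-3}{\delta}\Big)\Big),
\]
and on the rest of $\widehat W$ we set $\rho:=\delta$. Then $\delta\leq\rho\leq\eta$, and $\rho=\eta$ on $M\times[4,\infty)$. Treating the cases $x-3\leq2\delta$ and $x-3\geq2\delta$ separately one finds
\begin{equation}\label{eq.rho}
|\partial_x^j\rho|\leq C_j\rho^{1-j},\qquad j\geq1,
\end{equation}
with constants independent of $\delta$.

Fix also a smooth function $\kappa$ with $\kappa(x)=0$ for $x\leq5$, $\kappa'(x)>0$ for $x>5$, and $\kappa(x)=x$ for large $x$. We regard it as a function on $M\times[0,\infty)$ and extend it by $0$ to $\widehat W$. Now define
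\[
\tilde g:=\rho^{-2}g,\qquad w:=\omega(\psi/\rho),\qquad F:=G\circ w-\kappa .
\]
On $\widehat W_i$ we choose $\delta=\delta_i$ so small that $\inj(g)\geq\delta$ and
\begin{equation}\label{eq.delta}
\delta^{j+2}|\nabla^j\Rm^g|_g\leq1,\qquad
\delta^{j+1}|\nabla^{j+2}\psi_v|_g\leq1
\end{equation}
for all $v$ and $0\leq j\leq i$. This is possible because $g$ and $\psi$ are independent of $x$ outside a compact set. For each fixed $j$, the quantities in \eqref{eq.delta} are then bounded independently of $i$. Let $Z$ be the disjoint union of the manifolds $(\widehat W_i,\tilde g)$.

\subsection{Estimates for $\tilde g$ and $F$}

We first describe $F$ near a point $p$. Choose a vertex $v_0$ at which $\psi(p)$ is maximal, and put
\[
S:=\{v\mid\psi_v(p)\geq\psi_{v_0}(p)-\rho(p)\},\qquad
y:=\Big(\frac{\psi_v-\psi_{v_0}}{\rho}\Big)_{v\in S}.
\]
All $v\in S$ have $\lambda_v(p)\geq17\eta$. So $S$ is a simplex of $T$, and \eqref{eq.gram} applies to vectors supported in $S$. Near $p$ the other vertices have no influence on $w$. Hence
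\begin{equation}\label{eq.local}
F=H\circ y-\kappa\quad\text{near }p,\qquad y(p)\in[-1,0]^S,
\end{equation}
where $H=G|_S\circ\omega$ belongs to a finite list of smooth functions depending only on $n$.

\begin{lemma}\label{lem.bounded}
The manifold $Z$ has bounded geometry. The derivatives of $y$ at $p$ of each order are bounded independently of $p$ and $i$. In particular $dF$ is bounded.
\end{lemma}

\begin{proof}
Consider the metric $g_p:=\rho(p)^{-2}g$. Its curvature and the derivatives of its curvature at $p$ are uniformly bounded. On $M\times[3,\infty)$ this holds because $g_M$ has bounded geometry and $\rho\leq1$. Elsewhere $\rho=\delta$, and it follows from \eqref{eq.delta}. For the same two reasons the functions $(\psi_v-\psi_{v_0})/\rho(p)$, $v\in S$, have uniformly bounded $g_p$-derivatives of each order at least $2$ at $p$. Their first derivatives are bounded by \eqref{eq.gram}, and their values lie in $[-1,0]$. By \eqref{eq.rho} the function $\rho/\rho(p)$ has uniformly bounded $g_p$-derivatives at $p$. This gives the bounds for $y$, and for the curvature of $\tilde g$ and its derivatives. The bounds for $F$ follow from \eqref{eq.local}.

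On a $g_p$-ball of small fixed radius around $p$ the metrics $\tilde g$ and $g_p$ are uniformly equivalent, again by \eqref{eq.rho}. The volume of this ball is bounded from below. If $\rho(p)\leq2\delta$ this follows from the choice of $\delta$, and otherwise the ball lies in $M\times[3,\infty)$. By \cite{cgt} the injectivity radius of $Z$ is positive.
\end{proof}

\begin{lemma}\label{lem.crit}
Let $p_j\in Z$ satisfy $-1\leq F(p_j)\leq1$ and $|dF(p_j)|\to0$. Then, along a subsequence, $F(p_j)$ converges to a number in $(0,\frac1{16}]$, and for some $c>0$ we have $\nabla^2F\geq c$ on a $3$-dimensional subspace of $T_{p_j}Z$.
\end{lemma}

\begin{proof}
Where $\kappa>0$ the map $w$ is independent of $x$, so $\partial_xF=-\kappa'$, and $\rho=\eta$. Hence $\kappa'(p_j)\to0$. By the choice of $\kappa$, the function $\kappa$ and all its derivatives tend to $0$ at $p_j$.

After passing to a subsequence and numbering the vertices, we may assume that $S$, $v_0$, the subcomplex $Q\cap S$ and the function $H$ in \eqref{eq.local} are the same for all $j$, and that $y(p_j)\to\bar y$. The map $y$ takes values in $E_0:=\{\xi\in\R^S\mid\xi_{v_0}=0\}$. By \eqref{eq.gram}, $dy(p_j)$ has a right inverse $L_j\colon E_0\to T_{p_j}Z$ of uniformly bounded norm. Here we use that, where $d\rho\neq0$, the gradients of the $\psi_v$ are tangent to the level sets of $\rho$. Since $H$ is invariant under adding constants, $dF\circ L_j\to0$ gives $dH(\bar y)=0$.

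Let $\tau$ be the carrier of $\bar z:=\omega(\bar y)$. We have $G(\bar z)=\lim F(p_j)\leq1$, so $\tau\notin Q$. For $z$ in the open simplex $\tau$ define $\iota(z)\in\R^S$ by
\[
\iota(z)_v=\theta^{-1}(z_v)+s(\bar y)\ \text{ for }v\in\tau,\qquad
\iota(z)_v=\bar y_v\ \text{ for }v\notin\tau .
\]
Then $\iota$ is smooth, $\iota(\bar z)=\bar y$ and $\omega(\iota(z))=z$. Thus $H\circ\iota=G|_\tau$, and $\bar z$ is a critical point of $G|_\tau$. By Lemma~\ref{lem.G} we get $\bar z=\hat\tau$ and $0<G(\bar z)\leq\frac1{16}$. Moreover, the Hessian of $H$ at $\bar y$ is positive definite on a subspace of dimension $\dim\tau\geq3$. By the invariance of $H$ we may take this subspace in $E_0$. Finally, $\nabla^2y$ is bounded at $p_j$ and $dH(y(p_j))\to0$, so
\[
\nabla^2F(L_j\xi,L_j\xi)\to\nabla^2H(\bar y)(\xi,\xi)
\]
uniformly for unit vectors $\xi\in E_0$. The lemma follows.
\end{proof}

\subsection{The level set $F=1/2$}

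We now work on a single $\widehat W$. Let
\[
X:=\widehat W\setminus(N\times(3,\infty)),\qquad
V:=X\cap\{F\geq\tfrac12\},\qquad \Sigma:=\{F=\tfrac12\}.
\]
On $N\times[0,\infty)$ the map $w$ takes values in $N\subset Q$, so $F>1$ there. By Lemma~\ref{lem.crit}, applied to constant sequences, $F$ has no critical value in $[\frac14,\frac34]$. Hence $V$ is a compact bordism between $\Sigma$ and $N\times\{3\}$.

\begin{lemma}\label{lem.product}
The bordism $V$ is diffeomorphic to $N\times[0,1]$.
\end{lemma}

We use two results on cell-like maps. By Lacher \cite{lacher}, a proper cell-like map between Euclidean neighborhood retracts restricts to a homotopy equivalence over every open set. By Chapman \cite{chapman}, a cell-like map between compact polyhedra is a simple homotopy equivalence.

\begin{proof}
Let $X':=|T|\cup(|T_0|\times[3,\infty))$, where $|T_0|\times\{3\}$ is identified with $|T_0|\subset|T|$. This is a manifold with boundary $N$. Define $\Pi\colon X\to X'$ by $\Pi=w$ on $\{x\leq3\}$ and $\Pi=(w,x)$ on $M\times[3,\infty)$. The function $\rho$ is constant on $\{x\leq3\}$ and on each slice. So $\Pi$ is a proper cell-like map by Lemma~\ref{lem.cell}. We have $F=F'\circ\Pi$, where $F':=G-\kappa$ on $X'$.

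\emph{Step 1. The inclusion $N\times\{3\}\to V$ is a simple homotopy equivalence.}
We construct a retraction $r\colon\{F'\geq\frac12\}\to N$. First push the part in $|T_0|\times[3,\infty)$ to $x=3$. Next go through the simplices $\tau\notin Q$ in order of decreasing dimension, and project $\tau\cap\{G\geq\frac12\}$ from $\hat\tau$ onto $\partial\tau\cap\{G\geq\frac12\}$. By Lemma~\ref{lem.G} this is possible, and it leaves us with $Q$. Finally collapse $Q$ to $N$. Each of these maps is a strong deformation retraction whose homotopy runs inside its own point inverses. Hence every point inverse $P$ of $r$ is contractible.

Let $U$ be an open neighborhood of $P$ in $X'$. By Lacher's theorem $\Pi^{-1}(P)$ is null-homotopic in $\Pi^{-1}(U)$. As $\Pi$ is proper, every neighborhood of $\Pi^{-1}(P)$ contains a set of this form. So $r\circ\Pi\colon V\to N$ is cell-like, and hence a simple homotopy equivalence. Its restriction to $N\times\{3\}$ is $w$. This map is homotopic to the identity, since it sends each point into its carrier.

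\emph{Step 2. The manifold $\Sigma$ is connected and $\pi_1(\Sigma)\to\pi_1(V)$ is an isomorphism.}
Up to homotopy, the inclusion $\Sigma\to V$ is the inclusion of $\{\frac14<F<\frac34\}$ in $X\cap\{F>\frac14\}$. By Lacher's theorem we may replace it by the composition
\[
\{\tfrac14<F'<\tfrac34\}\subset\{F'>\tfrac14\}\setminus Q\subset\{F'>\tfrac14\}.
\]
Consider the flow on $X'$ generated by $-R$ on $|T|$ and by $-R+(x-3)\partial_x$ on $|T_0|\times[3,\infty)$. It preserves $X'\setminus Q$. By Lemma~\ref{lem.G}, the function $F'$ does not increase along it, has negative derivative where $\frac14\leq F'\leq\frac34$, and eventually falls below $\frac14$ on each orbit outside $Q$. So the first two sets both retract by deformation onto $\{\frac14<F'\leq\frac12\}$, and the first inclusion is a homotopy equivalence.

The complex $Q$ consists of the boundary $N$ and of smooth simplices of dimension at most $3$ in a manifold of dimension at least $6$. By general position, the second inclusion is bijective on $\pi_0$ and $\pi_1$.

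\emph{Step 3. Conclusion.}
By Step 1 and Poincar\'e duality, the homology of $(V,\Sigma)$ with coefficients in $\Z[\pi_1(V)]$ vanishes. With Step 2 it follows that $V$ is an $h$-cobordism. Its torsion vanishes by Step 1, and $\dim V\geq6$. The $s$-cobordism theorem gives the lemma.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm.seq} and Corollary~\ref{cor.open}}

By Lemmas~\ref{lem.bounded} and~\ref{lem.crit}, the function $F$ on $Z$ satisfies the assumptions of Proposition~\ref{prop.levels} with $t_0=-1$, $t_1=\frac12$ and some $c>0$.

The level set $F=-1$ is the graph over $\coprod M_i$ given by $\kappa(x)=1+G\circ w$. On it $x$ ranges in a compact subset of $(5,\infty)$. There $w$ is independent of $x$ and $\tilde g=\eta^{-2}(g_M+dx^2)$. So the projection of this level set to $\coprod M_i$ is a bounded diffeomorphism, and $g_M$ pulls back to a uniformly positive metric. Proposition~\ref{prop.levels} gives a uniformly positive metric on the level set $F=\frac12$. By Lemma~\ref{lem.product} this level set is diffeomorphic to $\coprod N_i$.

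Further, attaching the collar $V$ to $\widehat W_i\cap\{-1\leq F\leq\frac12\}$ gives $W_i$ with collars added at both ends. Hence $\widehat W_i\cap\{-1\leq F\leq\frac12\}$ is diffeomorphic to $W_i$, by a diffeomorphism which extends the projection to $M_i$. We use this diffeomorphism to transfer the metric to $N_i$. If $n\geq6$, the last assertion of Proposition~\ref{prop.levels} shows that the result lies in $\cS_{W_i}[g_M|_{M_i}]$. This proves Theorem~\ref{thm.seq}, and with it Theorems~\ref{thm.surgery} and~\ref{thm.main}. \qed

\medskip

For Corollary~\ref{cor.open}, let $N_1,N_2,\dots$ represent all diffeomorphism types of closed simply connected $n$-manifolds of positive scalar curvature. The proof of Corollary~\ref{cor.group} and Theorem~\ref{thm.seq} give a metric of bounded geometry with $\inf\Scal>0$ on their disjoint union. Choose two disjoint balls of a small fixed radius in each $N_i$, and use them to form the connected sum of $N_i$ with $N_{i+1}$ for all $i$. The compactness argument in Step 2 of the proof of Proposition~\ref{prop.levels} shows that both properties are preserved. It remains to rescale. \qed

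\appendix

\section{Details on triangulations}

\subsection{Stellar subdivision of a reduction}\label{app.stellar}

Since collapses persist, we only have to consider the deletion of a maximal simplex $s$, and a single starring at a face $\sigma$ of $s$ of positive dimension. Write $s=\sigma*\tau$, and let $o$ be the new vertex. The open simplices into which the interior of $s$ is divided are
\[
o*\sigma'*\tau,\qquad \emptyset\subseteq\sigma'\subsetneq\sigma .
\]
Fix a vertex $u$ of $\sigma$. First delete the simplex with $\sigma'=\sigma\setminus\{u\}$, which has the same dimension as $s$. Pair each remaining $\sigma'$ not containing $u$ with $\sigma'\cup\{u\}$. Taken in order of decreasing dimension, these pairs are elementary collapses.

\subsection{Existence of bounded triangulations}\label{app.triang}

If $M$ is a disjoint union of copies of finitely many closed Riemannian manifolds, we use one triangulation for each of them. This case of Theorem~\ref{thm.seq} suffices for Theorem~\ref{thm.main} and for Corollaries~\ref{cor.group}, \ref{cor.homotopy} and~\ref{cor.open}.

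In general we use the following result of Boissonnat, Dyer and Ghosh \cite{bdg}, which builds on \cite{dvw}. Fix the dimension, a bound for $|K|$, a positive lower bound for $\inj$, and a sufficiently small bound for the edge lengths. Then every closed manifold satisfying these bounds has a triangulation in which the simplex with vertices $p_0,\dots,p_n$ is parametrized by the center of mass map
\[
f(t)=\operatorname*{argmin}_q\ \sum_jt_j\,d(q,p_j)^2 ,
\]
and these maps are bi-Lipschitz with a constant depending only on the fixed data.

This bounds $df$ and $df^{-1}$. The point $f(t)$ solves $\sum_jt_j\operatorname{grad}d(\cdot,p_j)^2=0$, and the linearization of this equation is close to twice the identity. In bounded geometry the implicit function theorem therefore bounds $\nabla df$ as well.

\end{document}
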